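\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\il}{\langle}
\newcommand{\ir}{\rangle}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\title{Universality of extremes in driven lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

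\begin{document}
\maketitle

\begin{abstract}
We study the rightmost particles of a lattice gas on $\Z$ with a drift, started from a configuration that is empty to the right of some site. The gas is attractive, has finite range, bounded occupancy and product invariant measures, and its flux $J(\rho)=\gamma\rho-\beta\rho^2+O(\rho^3)$ satisfies $\beta>0$ and $J(\rho)<\gamma\rho$. This covers every irreducible finite-range exclusion or $K$-exclusion process with positive drift. We show that, up to time $t$ and from any such configuration, the first $t^{1/12}$ particles are approximated pathwise by Brownian particles with asymmetric collisions. The interaction enters only through the number $\tau=(\sigma^2-\beta)/(\sigma^2+\beta)$, where $\sigma^2$ is the variance rate of a lone particle.

It follows that, from a step profile, the extremal point process converges to a universal limit $\Xi_\tau$. Its order statistics have the Fredholm determinant laws that Tracy and Widom obtained for nearest-neighbor ASEP by the Bethe ansatz. Particles of diverging rank $m\le t^{1/12}$ have GUE Tracy--Widom fluctuations. As $\tau\uparrow1$, the process $\Xi_\tau$ rescales to the Poisson random measure with intensity $e^{-x}\,dx$ that describes the extremes of symmetric exclusion.
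\end{abstract}

\section{Introduction}

Conroy, Gonz\'alez Casanova and Sethuraman \cite{CGS} recently proved that the rightmost particles of symmetric $K$-exclusion, started from a step, converge after rescaling to a Poisson random measure with intensity proportional to $e^{-x}\,dx$. This extends the Gumbel law of \cite{CS}, and it agrees with the behavior of independent walks. Their work is motivated by the question of how far the law of the extremes is universal among particle systems with symmetric interactions. Here we take up the question of universality when the symmetry is dropped.

The benchmark is then the nearest-neighbor asymmetric simple exclusion process (ASEP), with rate $b$ to the right and rate $a=1-b\in(0,b)$ to the left. Put $\tau=a/b$. Tracy and Widom \cite{TW} showed that, from the step, the first particle satisfies
\begin{equation}\label{eq:TW1}
\lim_{t\to\infty}\P\bigg(\frac{X_1(t)-(b-a)t}{\sqrt t}\le y\bigg)=\det(I-\sK_\tau)_{L^2(y/(b-a),\,\infty)},
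\end{equation}
where
\begin{equation}\label{eq:kernel}
\sK_\tau(z,z')=\frac{b}{\sqrt{2\pi}}\exp\Big(-\frac{(a^2+b^2)(z^2+z'^2)}{4}+ab\,zz'\Big).
\end{equation}
Unlike the symmetric limit, this law retains the interaction. Its derivation rests on the Bethe ansatz, which is not available for general jump laws or for $K$-exclusion with $K\ge2$. The first particle is also known to be sensitive to the model. In the solvable systems of \cite{BC,BBCS} it fluctuates on the scale $t^{1/3}$, with two different limit laws. We show that \eqref{eq:TW1} nevertheless holds for a large class of lattice gases with no integrable structure, together with the joint limit of all the extreme trajectories.

\subsection{Discussion of results}

Consider first the model of \cite{CGS} without the symmetry assumption. A particle jumps from $x$ to $y$ at rate $K^{-1}p(y-x)\eta(x)(K-\eta(y))$, where the support of $p$ is finite and generates the group $\Z$. Let $\gamma=\sum_z zp(z)>0$ and $\sigma^2=\sum_z z^2p(z)$, and let $X_1(t)\ge X_2(t)\ge\cdots$ be the ordered positions. For every initial configuration with infinitely many particles and a rightmost one, we prove (Theorem \ref{pp}) that
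\begin{equation}\label{eq:intro}
\sum_{k\ge1}\delta_{(X_k(t)-\gamma t)/(\sigma\sqrt t)}\underset{t\to\infty}{\Longrightarrow}\Xi_\tau,
\qquad \tau=\frac{K\sigma^2-\gamma}{K\sigma^2+\gamma}.
\end{equation}
The limit is the configuration at time $1$ of infinitely many Brownian particles with asymmetric collisions, all started at the origin. Its largest point has the law \eqref{eq:TW1}. For example, the exclusion process with $p(1)=p(2)=1/2$ has only forward jumps, but its extremes are those of ASEP with $\tau=1/4$.

The same limit holds for attractive finite-range lattice gases with product invariant measures, under a condition on the flux which says that the front is the edge of a rarefaction fan. In general $\tau$ is determined by $\sigma^2$ and the curvature of the flux at zero density.

These limits come from our main result, Theorem \ref{main}, which couples the first $m$ particles to the Brownian system with error $m^2t^{1/4}$ up to logarithms. The coupling is uniform in the initial configuration. It is precise enough to give GUE Tracy--Widom fluctuations when $m\to\infty$ and $m\le t^{1/12}$ (Corollary \ref{os}). Theorem \ref{gumbel} makes the link with \cite{CGS}: the family $\Xi_\tau$, whose marginals at $\tau=0$ are those of extreme GUE eigenvalues, has the Poisson limit of the symmetric theory at its other end $\tau\uparrow1$.

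Brownian particles with asymmetric collisions are studied in \cite{KPS,SS,Sar,BBR}. The closest earlier approximation theorem is due to Karatzas, Pal and Shkolnikov \cite{KPS}, who obtain them as scaling limits of a fixed finite number of locally interacting walks that keep their order. When no particle is influenced by those behind it, as for queues in series, strong approximation goes back to Glynn and Whitt \cite{GW}; it was used to prove Tracy--Widom limits in \cite{BM,BS}. For ASEP, ranks between $1$ and $t$ were studied by Nejjar \cite{Nej}. For finite-range exclusion, Quastel and Sarkar \cite{QS} obtained KPZ limits at positive density for a class of initial data. That regime does not contain the extremes, and $\tau$ is not visible in it. To our knowledge, the limit law of even the first particle from the step was not known for non-nearest-neighbor exclusion with a drift, or for the model above with $K\ge2$.

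\subsection{Proof techniques}

The stirring representation and the semigroup inequality used in \cite{CGS} depend on symmetry, so we argue differently. A two-particle corrector, in the spirit of \cite{KV}, shows that the order statistics solve the Brownian reflection equations up to errors caused mainly by triple collisions. Since $\tau<1$, these equations are stable, and errors far behind a given particle are damped exponentially. The problem is to show that triple collisions near the front are rare, although the front is fed by infinitely many particles at positive density.

We regard the first $k$ particles as a perturbation of the $k$-particle system. A Feynman--Kac estimate then applies to them, at a cost proportional to $k$ plus the time for which particles $k$ and $k+1$ are in contact (Lemma \ref{transfer}). We use this twice. First, after a pigeonhole choice of $k$, it shows that collisions slow the leading particles down, which forces them to spread out. As a result, in each time interval of suitable length some gap behind the particles of interest never closes. In the second application we cut the system at that gap. The contact cost vanishes, and the triple collision time of the first $n$ particles is at most $n^5$ up to logarithms.

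Exact formulas enter only at the end. ASEP belongs to our class, so its known asymptotics identify the laws of the Brownian system.

\section{Preliminaries}

We define the lattice gas and its order statistics, construct the Brownian system, and state the results on ASEP that we use.

\subsection{The lattice gas}

Fix integers $K,R\ge1$. The process $\eta_t\in\{0,\dots,K\}^\Z$ has generator
\[
\sL f(\eta)=\sum_{x,y}c(x,y,\eta)\big(f(\eta^{x,y})-f(\eta)\big),\qquad \eta^{x,y}=\eta-\delta_x+\delta_y .
\]
The rates $c(x,y,\eta)\ge0$ are translation invariant, depend on $\eta$ only through its values in $[x-R,x+R]$, and vanish unless $0<|x-y|\le R$, $\eta(x)>0$ and $\eta(y)<K$. A lone particle performs a random walk with jump rates $p(z)=c(0,z,\delta_0)$, which we call a \emph{free walk}. We write
\[
\gamma=\sum_z zp(z),\qquad \sigma^2=\sum_z z^2p(z).
\]

\subsection{Step profiles and order statistics}

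A \emph{step profile} is any configuration with a rightmost particle. Its number of particles is denoted by $N\le\infty$. The positions at time $t$, listed with multiplicity, are $X_1(t)\ge X_2(t)\ge\cdots$. Particles may jump over each other, so `particle $k$' always means the particle of rank $k$. A jump changes $X_k$ only if $X_k$ lies between its endpoints, inclusive. Hence $X_k$ moves by at most $R$ at a time, at a rate bounded uniformly in $k$.

\subsection{Brownian particles with asymmetric collisions}\label{brownian}

Given $\tau\in[0,1]$, let $a=\tau/(1+\tau)$ and $b=1/(1+\tau)$. Let $N\le\infty$, with $N<\infty$ if $\tau=1$. For starting points $x_1\ge x_2\ge\cdots$ and independent standard Brownian motions $B_k$, consider
\begin{equation}\label{eq:W}
W_k(t)=x_k+B_k(t)+a\Lambda_k(t)-b\Lambda_{k-1}(t),\qquad W_1\ge W_2\ge\cdots .
\end{equation}
Here $\Lambda_0=0$, and $\Lambda_N=0$ if $N<\infty$. The other $\Lambda_k$ are continuous, nondecreasing, start from $0$, and increase only when $W_k=W_{k+1}$. By Skorokhod's lemma, \eqref{eq:W} is equivalent to
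\[
\Lambda_k(t)=\sup_{s\le t}\big[x_{k+1}-x_k+B_{k+1}(s)-B_k(s)+b\Lambda_{k-1}(s)+a\Lambda_{k+1}(s)\big]_+,\qquad 1\le k<N.
\]

As in \cite{HR}, we solve this by iteration from $\Lambda=0$. Write $\|f\|_t=\sup_{s\le t}|f(s)|$. Let $\mathsf P$ be the kernel of the walk that steps down with probability $b$ and up with probability $a$, killed at $0$ and $N$. Its Green function satisfies
\begin{equation}\label{eq:green}
g(k,j)\le A_N\,\tau^{(j-k)_+},\qquad A_N=\min\{(b-a)^{-1},2N\}.
\end{equation}
The iterates increase, and the difference between iterates $i+1$ and $i$ has norm at most $\sum_j\mathsf P^i(k,j)\|B_j-B_{j+1}\|_t$. So they converge locally uniformly to the minimal solution, and
\begin{equation}\label{eq:Lambda}
\Lambda_k(t)\le A_N\sum_{j<N}\tau^{(j-k)_+}\|B_j-B_{j+1}\|_t .
\end{equation}
In particular $\E\Lambda_k(t)\le C_\tau k\sqrt t$ when $\tau<1$. We call this solution the \emph{Brownian $\tau$-system}. It obeys Brownian scaling. It is \emph{packed} if all $x_k=0$. For the packed system with $N=\infty$ we set
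\[
\Xi_\tau=\sum_{k\ge1}\delta_{W_k(1)}.
\]

\begin{lemma}[Stability]\label{stability}
Let $(W,\Lambda)$ solve \eqref{eq:W}, let $n\le N$ be finite, and let $\eps\ge0$. Suppose that $Y_1\ge\cdots\ge Y_n$ satisfy
\[
Y_k=x_k+B_k+aL_k-bL_{k-1}+E_k\quad\text{on }[0,t].
\]
Assume that $L_0=0$, that the $L_k$ are continuous and nondecreasing with $L_k(0)=0$, and that $dL_k$ is carried by $\{Y_k-Y_{k+1}\le\eps\}$ for $k<n$. Then for $k\le n$,
\[
\|Y_k-W_k\|_t\le3A_n\Big(n\eps+\sum_{j\le n}\|E_j\|_t\Big)+\tau^{n-k}\|L_n-\Lambda_n\|_t .
\]
\end{lemma}

\begin{proof}
For $k<n$, put $H_k=L_k-(Y_k-Y_{k+1})$. Then $H_k\le L_k$ everywhere, and $L_k\le H_k+\eps$ almost everywhere for $dL_k$. Hence
\[
0\le L_k(s)-\sup_{s'\le s}[H_k(s')]_+\le\eps .
\]
Also $H_k=x_{k+1}-x_k+B_{k+1}-B_k+bL_{k-1}+aL_{k+1}+E_{k+1}-E_k$. Comparing with the equation for $\Lambda_k$, we see that $d_k=\|L_k-\Lambda_k\|_t$ satisfies
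\[
d_k\le\eps+\|E_k\|_t+\|E_{k+1}\|_t+bd_{k-1}+ad_{k+1},\qquad d_0=0 .
\]
Iterate this inequality and use \eqref{eq:green} for the walk killed at $0$ and $n$. That walk reaches $n$ from $k$ with probability at most $\tau^{n-k}$, so $d_k\le A_n(n\eps+2\sum_j\|E_j\|_t)+\tau^{n-k}d_n$. Finally, $\|Y_k-W_k\|_t\le\|E_k\|_t+ad_k+bd_{k-1}$.
\end{proof}

\subsection{Known limits for ASEP}

\begin{lemma}[\cite{TW,Nej}]\label{asep}
Let $\tau\in[0,1)$, and consider ASEP with right rate $b$ and left rate $a$, started from $X_k(0)=-k$. For each $m\ge1$ the limit
\[
\Phi_{m,\tau}(y)=\lim_{t\to\infty}\P\big(X_m(t)\ge(b-a)t+y\sqrt t\big)
\]
exists and is continuous in $y$. If $\tau>0$, then
\[
\Phi_{m,\tau}(y)=\frac1{2\pi i}\oint\frac{\det(I-w\sK_\tau)_{L^2(y/(b-a),\,\infty)}}{\prod_{k=0}^{m-1}(1-w\tau^k)}\,\frac{dw}{w},
\]
where $\sK_\tau$ is given by \eqref{eq:kernel} and the contour encloses all the poles. Moreover, with $F_{\rm GUE}$ the GUE Tracy--Widom distribution function,
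\begin{equation}\label{eq:nejjar}
\lim_{m\to\infty}\Phi_{m,\tau}\big(-\sqrt{b-a}\,(2\sqrt m+sm^{-1/6})\big)=F_{\rm GUE}(s),\qquad s\in\R.
\end{equation}
\end{lemma}

The formula is \cite[Theorem 2]{TW} after a reflection of space, and \eqref{eq:nejjar} is proved in \cite{Nej}. For $\tau=0$, $\Phi_{m,0}(y)$ is the probability that the largest eigenvalue of an $m\times m$ GUE matrix, with entries of unit variance, is at most $-y$ \cite{Bar,GTW}.

\section{Main results}

We make one assumption on the rates and one on the flux.

\begin{condition}\label{micro}
The rates have the following properties.
\begin{enumerate}[(i)]
\item There is a set $\sS$ generating the group $\Z$ such that $c(0,z,\eta)>0$ whenever $z\in\sS$, $\eta(0)>0$ and $\eta(z)<K$.
\item The process is attractive: two copies with $\eta_0\le\eta_0'$ can be coupled so that $\eta_t\le\eta_t'$ for all $t$.
\item There are positive weights $\pi(0),\dots,\pi(K)$ such that the measure $\pi(\eta)=\prod_x\pi(\eta(x))$ on finite configurations is invariant. We normalize $\pi(0)=\pi(1)=1$.
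\end{enumerate}
\end{condition}

For $0<\rho<K$, let $\nu_\rho$ be the product measure of density $\rho$ with marginals proportional to $\pi(i)\varphi^i$ for some $\varphi>0$. Let $\nu_K$ be the point mass at the full configuration. The flux is
\[
J(\rho)=E_{\nu_\rho}\Big[\sum_z z\,c(0,z,\eta)\Big].
\]
It has an expansion $J(\rho)=\gamma\rho-\beta\rho^2+O(\rho^3)$ at $\rho=0$, which defines $\beta$.

\begin{condition}\label{flux}
$\beta>0$, and $J(\rho)<\gamma\rho$ for all $0<\rho\le K$.
\end{condition}

Both conditions are assumed from now on, and we put
\[
\tau=\frac{\sigma^2-\beta}{\sigma^2+\beta}.
\]

\begin{remark}\upshape
\begin{enumerate}[(i)]
\item Condition \ref{flux} says that the gas is slower at every positive density than a lone particle. It holds if $J$ is concave and $J''(0)<0$. If instead $J(\rho)>\gamma\rho$ for some $\rho$, the entropy solution of $\partial_t\rho+\partial_xJ(\rho)=0$ from the full step has a front that moves faster than $\gamma$.
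\item The $K$-exclusion rates $K^{-1}p(y-x)\eta(x)(K-\eta(y))$ satisfy Condition \ref{micro} with $\pi(i)=K^{-i}\binom Ki$, whenever the support of $p$ is finite and generates $\Z$. Here $J(\rho)=\gamma\rho(1-\rho/K)$. So Condition \ref{flux} just says $\gamma>0$, and $\tau$ is as in \eqref{eq:intro}. In particular, the ASEP of Lemma \ref{asep} is covered, with the same $\tau$.
\item Other examples are the misanthrope processes $c=p(y-x)h(\eta(x),\eta(y))$ with product invariant measures \cite{Coc}. Condition \ref{flux} holds for them if $\gamma>0$, $h(1,0)=1$, $h(1,1)<1$ and $h(i,0)\le i$ for all $i$.
\end{enumerate}
\end{remark}

\subsection{Strong approximation and point process limit}

\begin{theorem}\label{main}
We have $\beta\le\sigma^2$, so that $\tau\in[0,1)$. There is a constant $C$, depending only on the rates, such that the following holds for every $D>0$ and all $t\ge t_0(D)$. For every step profile and every $m\le\min\{N,t^{1/12}\}$, the lattice gas can be coupled with the Brownian $\tau$-system started from $x_k=X_k(0)/\sigma$ so that
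\[
\P\Big(\max_{k\le m}\,\sup_{s\le t}\,\big|X_k(s)-\gamma s-\sigma W_k(s)\big|>m^2t^{1/4}(\log t)^C\Big)\le t^{-D}.
\]
\end{theorem}

We do not expect the exponent $1/12$ to be optimal.

\begin{theorem}\label{pp}
Let the initial step profile be random, and let it depend on $t$. Suppose that $N\to\infty$ (the value $N=\infty$ is allowed) and that $X_k(0)/\sqrt t\to0$ for each $k$, both in probability. Then for every $m$,
\[
\bigg(\frac{X_k(st)-\gamma st}{\sigma\sqrt t}\bigg)_{k\le m,\ s\le1}\underset{t\to\infty}{\Longrightarrow}\big(W_k(s)\big)_{k\le m,\ s\le1}
\]
in $D([0,1],\R^m)$, where $W$ is the infinite packed Brownian $\tau$-system. Moreover,
\[
\sum_{k}\delta_{(X_k(t)-\gamma t)/(\sigma\sqrt t)}\underset{t\to\infty}{\Longrightarrow}\Xi_\tau .
\]
\end{theorem}

Thus the limit does not depend on the initial density, and a block of particles whose size diverges arbitrarily slowly has the same extremes as the full step. Both statements fail in the symmetric case \cite{CGS}.

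The next result connects the two cases. Let $\lambda(dx)=e^{-x}\,dx$, and let PRM$(\lambda)$ be the Poisson random measure with this intensity.

\begin{theorem}\label{gumbel}
Let $n_\tau=(1-\tau)^{-1}$ and
\[
v_\tau(x)=\sqrt{2\log n_\tau}\,x-\log\frac{n_\tau^2}{\sqrt{4\pi\log n_\tau}}.
\]
Then $\Xi_\tau\circ v_\tau^{-1}\Rightarrow{\rm PRM}(\lambda)$ as $\tau\uparrow1$.
\end{theorem}

The map $v_\tau$ is the normalization used in \cite{CGS} for a short block of $n_\tau$ sites, after diffusive rescaling.

\subsection{Limit theorems for order statistics}

\begin{corollary}\label{os}
\begin{enumerate}[(a)]
\item Under the assumptions of Theorem \ref{pp}, for fixed $m\ge1$ and $y\in\R$,
\[
\lim_{t\to\infty}\P\big(X_m(t)\ge\gamma t+y\sigma\sqrt t\big)=\Phi_{m,\tau}(y).
\]
\item Fix an infinite step profile with $|X_k(0)|=O(k)$. If $m=m(t)\to\infty$ and $m\le t^{1/12}$, then for $s\in\R$,
\[
\lim_{t\to\infty}\P\bigg(\frac{X_m(t)-\gamma t+2\sqrt{\beta mt}}{\sqrt{\beta t}\;m^{-1/6}}\ge-s\bigg)=F_{\rm GUE}(s).
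\]
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement of Theorem \ref{pp}, applied to ASEP, and Lemma \ref{asep} show that the infinite packed system satisfies
\begin{equation}\label{eq:ident}
\P(W_m(1)\ge y)=\Phi_{m,\tau}(y).
\end{equation}
This gives (a). For (b), use Theorem \ref{main}. Then use Lemma \ref{stability}, with $\eps=0$, $E_k=X_k(0)/\sigma$ and $n=m+\lceil\log^2t\rceil$, to replace the Brownian system by the packed one. By \eqref{eq:Lambda} this costs $O(n^2)$ in probability. The total error is $o(\sqrt t\,m^{-1/6})$, because $m^{13/6}\le t^{13/72}$ and $13/72<1/4$. Since $\sigma^2(b-a)=\beta$, the claim follows from Brownian scaling, \eqref{eq:ident} and \eqref{eq:nejjar}.
\end{proof}

\section{Proofs of main results}

We first state three propositions and deduce the theorems from them. The propositions are proved in Section \ref{props}, using the inequalities of Section \ref{ineq}.

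\subsection{Proof outline for Theorem \ref{main}}\label{outline}

Dividing the rates by $\sigma^2$ changes time by a constant factor and leaves $\tau$ unchanged. So we assume $\sigma=1$, and allow $m\le Ct^{1/12}$. Then
\[
a=\frac{1-\beta}2,\qquad b=\frac{1+\beta}2 .
\]

Constants $C$ depend only on the rates and may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, it fails with probability at most $t^{-D}$ for $t\ge t_0(D)$, uniformly in the initial configuration and all other parameters. Polynomially many such events hold simultaneously w.o.p. We write $U\preceq V$ if $U\le(\log t)^CV$ w.o.p.\ for some $C$, and we put $r=\lceil\log^2t\rceil$.

We use two standard facts. First, each $X_k$ makes $\preceq1$ jumps in every unit subinterval of $[0,t]$. Second, if a martingale $M$ starts from $0$, has bounded jumps, and satisfies $\il M\ir_u\le t^C$, then
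\begin{equation}\label{eq:mart}
\|M\|_u\preceq1+\il M\ir_u^{1/2}.
\end{equation}
This follows from Bernstein's inequality for martingales \cite{vdG} and a union bound over dyadic values of $\il M\ir_u$.

In the three propositions, $N$ is finite but arbitrary, and particle ranks are at most $N$. Let
\[
Y_k(s)=X_k(s)-\gamma s,\qquad Z_k=X_k-X_{k+1},
\]
with $Z_k=\infty$ for $k\le0$ and for $k\ge N$. For a time interval $I$, define the contact time, the pair time and the triple time by
\[
G_k(I)=\int_I1(Z_k\le R)\,ds,\quad P_k(I)=\int_I1(Z_k\le r)\,ds,\quad T_k(I)=\int_I1(Z_{k-1}\le r,\,Z_k\le r)\,ds .
\]
We omit $I$ when $I=[0,t]$. The discrete local time is $L_k(s)=\int_0^s1(Z_k(s')=1)\,ds'$.

\begin{prop}[Approximate reflection equations]\label{decomp}
We have $\beta\le1$. On an extended probability space there are independent standard Brownian motions $B_k$ such that
\[
Y_k=Y_k(0)+B_k+aL_k-bL_{k-1}+E_k,
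\]
where
\[
\|E_k\|_t\preceq1+(P_{k-1}+P_k)^{1/2}+T_{k-1}+T_k+T_{k+1}.
\]
\end{prop}

\begin{prop}[Collisions among the first $k$ particles]\label{collisions}
Let $k\le t$ and $1\le u\le t$, and let $I\subset[0,t]$ be a deterministic interval of length at most $u$. Then
\[
\sum_{j<k}T_j(I)\preceq k^2\big(k+G_k(I)\big),\qquad\sum_{j<k}P_j(I)\preceq k\sqrt u\,\big(k+G_k(I)\big).
\]
\end{prop}

The next proposition will provide ranks $k$ with $G_k(I)=0$.

\begin{prop}[Displacement and spreading]\label{spread}
Let $1\le u\le t$.
\begin{enumerate}[(a)]
\item If $k\le u$, then $\|Y_k-Y_k(0)\|_u\preceq\sqrt{ku}$.
\item There are constants $\delta,C_0>0$ such that, if $(\log t)^{C_0}\le n\le\sqrt u$, then w.o.p.
\[
Y_{k+8n}(u)\le Y_k(0)-\delta\sqrt{nu}.
\]
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1: reduction to finitely many particles.} If $N=\infty$, keep only the first $N'=\lceil t^3\rceil$ particles, and run both systems with the same Poisson clocks. The rightmost site at which they have differed advances by bounded steps at a bounded rate. So w.o.p.\ they agree to the right of $X_{N'}(0)+t^2$ up to time $t$. Also w.o.p., $X_m(s)\ge X_m(0)-t^2>X_{N'}(0)+t^2$ for $s\le t$. Hence their first $m$ particles coincide, and we may take the lattice gas to be finite. The Brownian system keeps its original starting points.

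\medskip
\emph{Step 2: gaps that stay open.} Let $\omega$ be the power of $\log t$ implicit in Proposition \ref{spread}(a). Let $\omega_1=(\log t)^{C_1}$, with $C_1$ large. Put
\[
n=m+\lceil\omega_1^5\rceil,\qquad n'=\lceil\omega_1n\rceil,\qquad h=n^{-2}\omega_1^{-3},\qquad s_i=n^4(1+h)^i .
\]
The intervals $I_i=[s_i,s_{i+1}]\cap[0,t]$ with $i\ge0$ and $s_i<t$ cover $[n^4,t]$, and their number is $\preceq n^2$. We claim that w.o.p.
\begin{equation}\label{eq:cut}
\text{for every $i$ there is a $k$ with }\ \min\{n,N\}\le k\le9n'\ \text{ and }\ G_k(I_i)=0 .
\end{equation}
If $N\le n+8n'$, take $k=N$. Otherwise, since $n'\le n^2\le\sqrt{s_i}$, Proposition \ref{spread} gives
\[
X_n(s_i)-X_{n+8n'}(s_i)\ge\delta\sqrt{n's_i}-\omega\sqrt{ns_i}\ge\tfrac\delta2\sqrt{n's_i}.
\]
So some $k\in[n,n+8n')$ has $Z_k(s_i)\ge\frac\delta{16}\sqrt{s_i/n'}$. We have $9n'\le hs_i$. By the Markov property and Proposition \ref{spread}(a), each gap with index below $9n'$ changes during $I_i$ by at most
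\[
2\omega\sqrt{9n'hs_i}\le12\,\omega\,\omega_1^{-1/2}\sqrt{s_i/n'}\le\tfrac{\delta}{32}\sqrt{s_i/n'} .
\]
Since $s_i/n'\ge n^2\to\infty$, the gap $Z_k$ exceeds $R$ throughout $I_i$. This proves \eqref{eq:cut}.

\medskip
\emph{Step 3: counting collisions.} Proposition \ref{collisions} holds simultaneously for all the $I_i$ and all $k\le9n'$. By \eqref{eq:cut},
\[
\sum_{j<n}T_j(I_i)\preceq n^3,\qquad\sum_{j<n}P_j(I_i)\preceq n^2\sqrt{ht}\le n\sqrt t .
\]
The interval $[0,n^4]$ contributes at most $n^5$ to either sum. Therefore
\[
\sum_{j<n}T_j\preceq n^5,\qquad\sum_{j<n}P_j\preceq n^3\sqrt t .
\]

\medskip
\emph{Step 4: conclusion.} Let $n_1=\min\{N,m+r\}$, so that $n_1+1<n$. By Proposition \ref{decomp} and the Cauchy--Schwarz inequality,
\[
\sum_{k\le n_1}\|E_k\|_t\preceq n^2t^{1/4}+n^5\preceq m^2t^{1/4}.
\]
Drive the Brownian system by the motions $B_k$ of Proposition \ref{decomp}, adding independent ones for the particles removed in Step 1. Apply Lemma \ref{stability} to the first $n_1$ particles, with $\eps=1$. Here $A_{n_1}\le1/\beta$. The boundary term vanishes if $n_1=N$. Otherwise, for $k\le m$, it is at most $\tau^r(t+\Lambda_{n_1}(t))$. This is at most $1$ w.o.p., by \eqref{eq:Lambda} and Markov's inequality. Hence $\max_{k\le m}\|Y_k-W_k\|_t\preceq m^2t^{1/4}$. \qed

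\subsection{Proof of Theorem \ref{pp}}

Condition on the initial configuration. By Theorem \ref{main} and Brownian scaling, the first $m$ rescaled trajectories are within $o(1)$, in probability, of those of a Brownian $\tau$-system $(W',\Lambda')$ with $N$ particles started from $x_k=X_k(0)/(\sigma\sqrt t)$. Drive the infinite packed system $W$ by the same Brownian motions. For $k\le n\le N$, Lemma \ref{stability} gives
\[
\|W_k'-W_k\|_1\le C\sum_{j\le n}|x_j|+\tau^{n-k}\big(\Lambda_n(1)+\Lambda_n'(1)\big).
\]
The last term has expectation at most $Cn\tau^{n-k}$. Letting $t\to\infty$ and then $n\to\infty$ proves the first statement, and with it \eqref{eq:ident}.

By \eqref{eq:ident} and \eqref{eq:nejjar}, $W_m(1)\downarrow-\infty$ almost surely. So, for any $y$ and large $m$, with probability close to one only the first $m$ rescaled particles lie to the right of $y$. The convergence of the point processes follows. \qed

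\subsection{Proof of Theorem \ref{gumbel}}

\emph{Step 1: a moment identity.} We use a form of Sch\"utz's duality \cite{Sch}. Consider the ASEP of Lemma \ref{asep}. For a bounded function $f$ of $n$ ordered positions, put
\[
\hat f(\eta)=\sum_{k_1<\cdots<k_n}\tau^{k_1+\cdots+k_n}f(X_{k_1},\dots,X_{k_n}).
\]
Then $\sL\hat f=\widehat{\sL f}$. Indeed, the two sides differ only by the jumps of selected particles that are blocked by unselected neighbors. If particles $k$ and $k+1$ are adjacent, the term that selects $k$ but not $k+1$ cancels the term that selects $k+1$ but not $k$, because $a\tau^k=b\tau^{k+1}$. Consequently $\E\hat f(\eta_t)=\widehat{e^{t\sL}f}(\eta_0)$.

Rescale and let $t\to\infty$. By Theorem \ref{main} and Lemma \ref{stability}, the $n$-particle ASEP converges to the packed $n$-particle system $W^{[n]}$. With Theorem \ref{pp} and dominated convergence, we get
\begin{equation}\label{eq:dual}
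\E\sum_{k_1<\cdots<k_n}\tau^{k_1+\cdots+k_n}f\big(W_{k_1}(1),\dots,W_{k_n}(1)\big)=\E f\big(W^{[n]}(1)\big)\prod_{i=1}^n\frac{\tau^i}{1-\tau^i}.
\end{equation}
This holds for bounded continuous $f$, and hence for bounded Borel $f$. As $\tau\uparrow1$, the product is asymptotic to $n_\tau^n/n!$.

\medskip
\emph{Step 2: comparison with independent particles.} The system $W^{[n]}$ solves \eqref{eq:W} with $a=b=1/2$ up to the errors $E_k=-\frac12(b-a)(\Lambda_k+\Lambda_{k-1})$, and $b-a\le1/n_\tau$. The solution with $a=b=1/2$ has the law of $n$ ranked independent Brownian motions (see \cite{KPS}). By Lemma \ref{stability} and \eqref{eq:Lambda}, the two systems differ by at most $C_nn_\tau^{-1}\max_k\|B_k\|_1$. This is at most $C_nn_\tau^{-1}\log n_\tau$, outside an event of probability $o(n_\tau^{-n})$.

Let $A$ be a finite union of nondegenerate intervals, bounded below. The Gaussian tail asymptotics now give
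\[
\P\big(v_\tau(W^{[n]}_k(1))\in A\text{ for all }k\le n\big)\sim(\lambda(A)/n_\tau)^n.
\]
Let $\Sigma_n(A)$ be the $n$th elementary symmetric function of the numbers $\tau^k1(v_\tau(W_k(1))\in A)$, $k\ge1$. By \eqref{eq:dual}, $\E\Sigma_n(A)\to\lambda(A)^n/n!$.

\medskip
\emph{Step 3: removing the weights.} Write $\Theta=\Xi_\tau\circ v_\tau^{-1}$. We have $\P(\Theta(y,\infty)\ge M)\le\E\Sigma_1(y,\infty)/(M\tau^M)$, so $\Theta(y,\infty)$ is tight as $\tau\uparrow1$. Hence $\Sigma_n(A)-\binom{\Theta(A)}n\to0$ in probability. Since the weights lie in $[0,1]$, we have $\Sigma_n^2\le C_n\sum_{i=n}^{2n}\Sigma_i$, so $\Sigma_n(A)$ is uniformly integrable. Every subsequential limit of $\Theta(A)$ therefore has the factorial moments of the Poisson law with mean $\lambda(A)$, and is equal to that law. By \cite[Theorem 4.15]{Kal}, $\Theta\Rightarrow{\rm PRM}(\lambda)$. \qed

\section{Dirichlet form and exponential inequalities}\label{ineq}

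Let $\Omega_k$ be the set of configurations with $k$ particles, and write $\il f\ir=\sum_{\xi\in\Omega_k}\pi(\xi)f(\xi)$. The generator is bounded on $L^2(\Omega_k,\pi)$. By the invariance of $\pi$,
\[
\sD(f):=-\il f\sL f\ir=\frac12\sum_{x,y}\big\il c(x,y,\xi)(f(\xi^{x,y})-f(\xi))^2\big\ir .
\]
Throughout this section $f\in L^2(\Omega_k,\pi)$, and no constant depends on $k$.

\begin{lemma}\label{paths}
For $w\ge1$, write $\xi\sim_x\xi'$ if $\xi,\xi'\in\Omega_k$ agree outside $[x-w,x+w]$. Then
\[
\sum_x\sum_{\xi\sim_x\xi'}\pi(\xi)\big(f(\xi')-f(\xi)\big)^2\le C_w\sD(f).
\]
\end{lemma}

\begin{proof}
Call a move $\xi\to\xi^{y,y'}$ within $\Omega_k$ admissible if $y'-y\in\sS\cup(-\sS)$. Either this move or its reverse has a rate bounded below. The contents of two such sites $y,y'$ can be exchanged in at most $K$ admissible moves.

Join $y$ to $y+1$ by a fixed self-avoiding path with steps in $\sS\cup(-\sS)$. Carry the content of $y$ by exchanges to the last site before $y+1$, move one particle to $y+1$, and undo the exchanges. This realizes $\xi\to\xi^{y,y+1}$. Nearest-neighbor moves connect any two configurations of an interval with the same number of particles. So if $\xi\sim_x\xi'$, then $\xi$ and $\xi'$ are joined by at most $C_w$ admissible moves, all within distance $C_w$ of $x$. The weight $\pi$ changes by a bounded factor along this chain, and each move belongs to the chains of at most $C_w$ triples $(x,\xi,\xi')$. The Cauchy--Schwarz inequality completes the proof.
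\end{proof}

For $\xi\in\Omega_k$, let $Q_1(\xi)$ be the number of $j<k$ with $Z_j\le r$. Let $Q_2(\xi)$ be the number of $j<k$ with $Z_{j-1}\le r$ and $Z_j\le r$.

\begin{lemma}\label{sobolev}
For every integer $\ell\ge2$,
\begin{align*}
\il Q_1f^2\ir&\le Crk\big(\ell\,\sD(f)+k\ell^{-1}\il f^2\ir\big),\\
\il Q_2f^2\ir&\le Cr^2k^2\big((\log\ell)\,\sD(f)+k\ell^{-2}\il f^2\ir\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $d\in\{1,2\}$ and $i\in\{0,1,\dots\}^d$. Let $A(x,i)$ be the event $\{\xi\ge\delta_x+\delta_{x+i_1}\}$ if $d=1$, and $\{\xi\ge\delta_x+\delta_{x+i_1}+\delta_{x+i_1+i_2}\}$ if $d=2$. Put
\[
F(i)=\Big(\sum_x\il f^21_{A(x,i)}\ir\Big)^{1/2}.
\]
Then $\il Q_df^2\ir\le K(r+1)^d\sup_iF(i)^2$.

First restrict $F$ to $\{1,2,\dots\}^d$. There $\sum_iF(i)^2\le k^{d+1}\il f^2\ir$. Let $\xi^{(y)}$ be $\xi$ with the contents of $y$ and $y+1$ exchanged. This map preserves $\pi$. With $y=x-1$, it sends $A(x,i)$ to the event with $x$ decreased and $i_1$ increased by one. With $y=x+i_1+i_2$, it increases $i_2$ by one. In either case the triangle inequality bounds the squared increment of $F$ by
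\[
\sum_x\big\il(f(\xi^{(y)})-f(\xi))^21_{A(x,i)}\big\ir .
\]
For given $\xi$ and $y$, at most $k^d$ pairs $(x,i)$ contribute. By Lemma \ref{paths}, $\sum|\nabla F|^2\le Ck^d\sD(f)$.

For two points $i,i'$ of the box $i+\{0,\dots,\ell-1\}^d$ we have $F(i)^2\le2F(i')^2+2\mathcal R\sum|\nabla F|^2$, where $\mathcal R$ is the effective resistance between them in the box. It is at most $\ell$ if $d=1$, and at most $C\log\ell$ if $d=2$. Averaging over $i'$ gives the required bound on $F(i)^2$.

Now let $i_1=0$, and let $i'$ be $i$ with first coordinate $1$. If $\xi\in A(x,i)$, then either $\xi\in A(x-1,i')$, or $\xi(x-1)=0$ and $\xi^{x,x-1}\in A(x-1,i')$. By Lemma \ref{paths}, $F(i)^2\le CF(i')^2+C\sD(f)$. The case $i_2=0$ is symmetric.
\end{proof}

The next lemma is the microscopic form of Condition \ref{flux}. Define the excess current
\[
e(\eta)=\sum_z z\,c(0,z,\eta)-\gamma\eta(0).
\]
It depends on the sites in $[-R,R]$, and it vanishes unless they hold at least two particles. Let $e_i$ be the sum of $\pi(\xi)e(\xi)$ over the configurations of $[-R,R]$ with $i$ particles. We have $J(\rho)-\gamma\rho=E_{\nu_\rho}[e]=e_2\varphi^2+O(\varphi^3)$ and $\rho=\varphi+O(\varphi^2)$. Hence
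\begin{equation}\label{eq:e2}
e_2=-\beta .
\end{equation}
For $\xi\in\Omega_k$, let $\sE(\xi)=\sum_xe(\xi(x+\cdot))$, and let $Q_0(\xi)$ be the number of $j<k$ with $Z_j\le R$.

\begin{lemma}\label{slow}
There is a constant $c_*>0$ such that $\il(\sE+c_*Q_0)f^2\ir\le C\sD(f)$.
\end{lemma}

\begin{proof}
For $w>R$, let $\bar e_w(i)$ be the $\pi$-weighted average of $e$ over the configurations of $[-w,w]$ with $i$ particles. It vanishes for $i\le1$. We claim that, for large $w$,
\[
\bar e_w(i)<0\qquad\text{for all }2\le i\le K(2w+1).
\]
It suffices to check this along sequences with $w\to\infty$ and $i/(2w+1)\to\rho$. If $\rho>0$, the equivalence of ensembles \cite[Appendix 2]{KL} gives $\bar e_w(i)\to J(\rho)-\gamma\rho<0$. If $\rho=0$, let $\Pi(i)$ be the total weight of the configurations of $i$ particles on $2(w-R)$ sites, with $\Pi(i)=0$ for $i<0$. Then $\bar e_w(i)$ is a positive multiple of $\sum_{l\ge2}e_l\Pi(i-l)$. Adding a particle at an empty site shows that $(2(w-R)-i+1)\Pi(i-1)\le i\,\Pi(i)$. So the term $l=2$ dominates, and it is negative by \eqref{eq:e2}. This proves the claim.

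Fix such a $w$. Let $n_x$ be the number of particles in $[x-w,x+w]$, and let $Q=\sum_x1(n_x\ge2)$. Then $Q\ge Q_0/K$, and $\sum_x\bar e_w(n_x)\le-c_0Q$ for some $c_0>0$. Let $f_x$ be the conditional $\pi$-mean of $f$ given the configuration outside $[x-w,x+w]$. The function $g_x=e(\xi(x+\cdot))-\bar e_w(n_x)$ is bounded, has conditional mean zero, and vanishes when $n_x\le1$. Hence
\[
\il g_xf^2\ir=\il g_x(f^2-f_x^2)\ir\le C\il(f-f_x)^2\ir^{1/2}\il1(n_x\ge2)f^2\ir^{1/2}.
\]
By Lemma \ref{paths}, $\sum_x\il(f-f_x)^2\ir\le C\sD(f)$. Summing over $x$,
\[
\il\sE f^2\ir\le-c_0\il Qf^2\ir+C\sD(f)^{1/2}\il Qf^2\ir^{1/2}\le-\tfrac{c_0}2\il Qf^2\ir+C\sD(f).\qedhere
\]
\end{proof}

We now transfer such inequalities to the first $k$ particles of a larger system. When $k=N$, this is the usual Feynman--Kac bound (cf.\ \cite[Appendix 1]{KL}).

\begin{lemma}\label{transfer}
Let $N<\infty$ and $k\le\min\{N,t\}$, and let $\xi_s=\sum_{j\le k}\delta_{X_j(s)}$. Suppose that $V:\Omega_k\to\R$ is bounded and that, for some $\kappa\ge0$,
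\[
\il Vf^2\ir\le\sD(f)+\kappa\il f^2\ir\qquad\text{for all }f .
\]
Then, for every deterministic interval $I\subset[0,t]$ and uniformly in $V$,
\[
\int_IV(\xi_s)\,ds\preceq\kappa|I|+k+G_k(I).
\]
\end{lemma}

\begin{proof}
By the Markov property we may take $I=[0,u]$.

\emph{The jumps of $\xi$.} Suppose a particle jumps from $x$ to $y$. If it is one of the first $k$, then in $\xi$ a particle moves from $x$ to $\max\{y,X_{k+1}\}$. Otherwise, a particle of $\xi$ moves from $X_k$ to $\max\{y,X_k\}$. So every jump of $\xi$ moves one particle by at most $R$. Let $q(\eta,\xi')$ be the total rate at which $\xi$ jumps to $\xi'\ne\xi$ when the full configuration is $\eta$. Call a move of $\xi$ \emph{exceptional} if $Z_k\le R$ and the move starts in $[X_k,X_k+R]$. For all other moves, $q(\eta,\xi^{x,y})=c(x,y,\xi)$. The exceptional moves have total rate at most $C1(Z_k\le R)$, for the rates $q$ and also for the rates $c(\cdot,\cdot,\xi)$.

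\emph{A reference process.} Let $\sL'$ be the generator on $\Omega_k$ with rates
\[
q'(\xi,\xi^{x,y})=c(x,y,\xi)+t^{-1}\min\{1,\pi(\xi^{x,y})/\pi(\xi)\}
\]
for all moves within $\Omega_k$ with $0<|x-y|\le R$. The added part is reversible for $\pi$. Hence $\il f(\sL'+V)f\ir\le\kappa\il f^2\ir$, and $e^{s(\sL'+V)}$ has norm at most $e^{\kappa s}$. Let $A\subset\Omega_k$ consist of the configurations whose ordered positions are within $t^2$ of those of $\xi_0$. Put $U(s,\cdot)=e^{(u-s)(\sL'+V)}1_A\ge0$. Then
\begin{equation}\label{eq:U}
U(0,\xi_0)\le e^{\kappa u}\big(\pi(A)/\pi(\xi_0)\big)^{1/2}\le e^{\kappa u}(Ct)^k .
\end{equation}

\emph{Change of measure.} Let $\bar q$ and $\bar q'$ be the total rates, and put
\[
M_s=\exp\Big(\int_0^s\big(\bar q(\eta_v)-\bar q'(\xi_v)\big)\,dv\Big)\prod_{v\le s:\ \xi_v\ne\xi_{v-}}\frac{q'(\xi_{v-},\xi_v)}{q(\eta_{v-},\xi_v)} .
\]
The drift of $M_se^{\int_0^sV(\xi_v)dv}U(s,\xi_s)$ is a positive multiple of
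\[
\partial_sU+VU-\bar q'U+\sum_{\xi':\,q(\eta,\xi')>0}q'(\xi,\xi')U(s,\xi')\ \le\ (\partial_s+V+\sL')U=0 .
\]
So this process is a nonnegative supermartingale. We have $\xi_u\in A$ w.o.p. By \eqref{eq:U} and Markov's inequality, w.o.p.
\[
\int_0^uV(\xi_s)\,ds\le\kappa u+Ck\log t+r-\log M_u .
\]
Now $\bar q'-\bar q\le Ck/t+C1(Z_k\le R)$. The ratio $q'/q$ is at least $1$ for ordinary moves, and at least $(Ct)^{-1}$ for exceptional ones. The number of exceptional jumps has compensator at most $CG_k(I)$, so it is $\preceq1+G_k(I)$ by \eqref{eq:mart}. Hence $-\log M_u\preceq k+G_k(I)$.
\end{proof}

\section{Proofs of Propositions \ref{decomp}, \ref{collisions} and \ref{spread}}\label{props}

\subsection{Proof of Proposition \ref{decomp}}

Consider first two particles. Their gap is a Markov chain on $\{0,1,\dots\}$, with the state $0$ omitted if $K=1$. Let $\sG$ be its generator. By Condition \ref{micro}(iii) and translation invariance, it has the invariant measure $\mu$ with $\mu(0)=\pi(2)$ and $\mu(z)=1$ for $z\ge1$. For $z>R$,
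\begin{equation}\label{eq:gap}
\sG f(z)=\sum_y\big(p(y)+p(-y)\big)\big(f(z+y)-f(z)\big).
\end{equation}
Let $d_1(z)$ and $d_2(z)$ be the drifts of $Y_1$ and $Y_2$ when the gap is $z$. They vanish for $z>R$.

\begin{lemma}\label{corrector}
The gap chain is irreducible and recurrent. There are exponentially decaying functions $\phi_1,\phi_2$ such that
\[
d_1+\sG\phi_1=a1_{\{1\}},\qquad d_2+\sG\phi_2=-b1_{\{1\}} .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:gap}, the chain reaches $[0,R]$ almost surely from every state. So it has a closed recurrent class. The restriction of $\mu$ to this class is subinvariant, and hence invariant by recurrence. Therefore no transition enters the class from outside. By the proof of Lemma \ref{paths}, any two states are joined by moves that are each possible in at least one direction. So the class is the whole state space.

Next we compute the means of $d_1$ and $d_2$. Since $d_1+d_2=\sE$, \eqref{eq:e2} gives $\mu(d_1+d_2)=-\beta$. The function $d_1-d_2$ is $\sG$ applied to the identity. Let $M>2R$. The function $(M-z)_+=M-z+(z-M)_+$ has finite support, so its image under $\sG$ has $\mu$-mean zero. By \eqref{eq:gap},
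\[
\mu(d_1-d_2)=\sum_z\sG\big[(\cdot-M)_+\big](z)=\sum_{y>0}\big(p(y)+p(-y)\big)y^2=1 .
\]
Thus $\mu(d_1)=a$ and $\mu(d_2)=-b$.

It remains to solve $\sG\phi=g$ when $g$ has finite support and $\mu(g)=0$. Let $H$ be the hitting time of $1$, and put $\phi(z)=-\E_z\int_0^Hg(Z_1(s))\,ds$. This function is bounded, and it solves the equation for $z\ne1$. It also solves it at $1$, because the expected integral of $g$ over a cycle from $1$ is proportional to $\mu(g)$. For large $z$, $\phi$ is a bounded solution of a linear recurrence with constant coefficients. Since $\sS$ generates $\Z$, the only characteristic root of modulus one is $1$. So $\phi$ converges exponentially fast to a constant, which we subtract.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{decomp}]
For two particles, $Y_1+\phi_1(Z_1)-aL_1$ is a martingale. By attractiveness $X_1$ dominates a free walk, so $\E Y_1(s)\ge Y_1(0)$. By recurrence $\E L_1(s)\to\infty$. Hence $a\ge0$, that is, $\beta\le1$.

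For general $N$, set $\phi_i(\infty)=0$ and
\[
\tilde Y_k=Y_k+\phi_1(Z_k)+\phi_2(Z_{k-1}).
\]
Its drift is always bounded. Suppose that no two consecutive gaps among $Z_{k-2},\dots,Z_{k+1}$ are at most $r$. Then particle $k$ is either alone or in a pair, at distance more than $r$ from all other particles. By Lemma \ref{corrector}, the drift of $\tilde Y_k$ is then
\[
a1(Z_k=1)-b1(Z_{k-1}=1)+O(e^{-r/C}).
\]

Let $\zeta_k$ start from $0$. Let it copy the jumps of $X_k$ while $Z_{k-1},Z_k>r$, and copy the jumps of an independent auxiliary free walk at all other times. The process that counts the jumps of $\zeta_k$ of size $z$ has compensator $p(z)s$, and no two of these counting processes jump together. By Watanabe's characterization they are independent Poisson processes. So the $\zeta_k$ are independent free walks. The Koml\'os--Major--Tusn\'ady theorem \cite{KMT}, applied to each walk separately, gives independent Brownian motions with $\sup_{s\le t}|\zeta_k(s)-\gamma s-B_k(s)|\preceq1$.

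Up to an error $\preceq1$, the function $E_k(s)$ therefore equals
\[
\tilde Y_k(s)-\tilde Y_k(0)-\big(\zeta_k(s)-\gamma s\big)-aL_k(s)+bL_{k-1}(s).
\]
The compensator of this process is bounded by $1+C(T_{k-1}+T_k+T_{k+1})$. Its jumps are bounded, occur at a bounded rate, and have size $O(e^{-r/C})$ while $Z_{k-1},Z_k>r$. So its martingale part has bracket at most $1+C(P_{k-1}+P_k)$. Now apply \eqref{eq:mart}.
\end{proof}

\subsection{Proof of Proposition \ref{collisions}}

Take $\ell=\lceil2\sqrt u\rceil$ in Lemma \ref{sobolev}. The functions $Q_1/(Crk\ell)$ and $Q_2/(Cr^2k^2\log\ell)$ then satisfy the hypothesis of Lemma \ref{transfer} with $\kappa\le Ck/u$. Since $\int_IQ_1(\xi_s)\,ds=\sum_{j<k}P_j(I)$ and $\int_IQ_2(\xi_s)\,ds=\sum_{j<k}T_j(I)$, both bounds follow. \qed

\subsection{Proof of Proposition \ref{spread}}

We begin with the lower bound in part (a).

\begin{lemma}\label{lower}
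For $k\le t$ and $1\le u\le t$, we have $\sup_{s\le u}\big(Y_k(0)-Y_k(s)\big)\preceq k+\sqrt{ku}$.
\end{lemma}

\begin{proof}
As long as $Z_{j-1}>R$, the particles $j,j+1,\dots$ move as if the first $j-1$ were absent. By attractiveness, the first particle of such a system dominates a free walk. Apply this from each integer time, and use the bound on the number of jumps in unit intervals. It follows that, simultaneously for all $j\le k$ and all $s'\le s''\le t$ such that $Z_{j-1}>R$ on $(s',s'')$,
\begin{equation}\label{eq:excursion}
Y_j(s')-Y_j(s'')\preceq1+\sqrt{s''-s'} .
\end{equation}

Given $s\le u$, put $s_k=s$ and $s_{j-1}=\sup\{s'\le s_j:Z_{j-1}(s')\le R\}$, with $\sup\varnothing=0$. Stop at the first index $i$ with $s_{i-1}=0$. There is one, since $Z_0=\infty$. For $j>i$ we have $Y_j(s_{j-1})\ge Y_{j-1}(s_{j-1})-3R$. Also $Y_i(0)\ge Y_k(0)$. Adding \eqref{eq:excursion} over the intervals $[s_{j-1},s_j]$ gives
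\[
Y_k(0)-Y_k(s)\preceq k+\sum_{j=i}^k\sqrt{s_j-s_{j-1}}\le k+\sqrt{ku}.\qedhere
\]
\end{proof}

Let $S_k=Y_1+\cdots+Y_k$. The next lemma says that contacts slow the leading particles down.

\begin{lemma}\label{drag}
Let $1\le u\le t$ and $N\ge t$. There is a power $\omega$ of $\log t$ such that the following holds w.o.p. For every integer $n\in[\omega r,t/8]$ and every $I=[s,s']\subset[0,u]$, there is a $k\in[4n,8n]$ with
\begin{equation}\label{eq:drag}
S_k(s')-S_k(s)+\frac{c_*}2\sum_{j<k}G_j(I)\le C\omega\big(n+\sqrt{nu}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $k\le t$, and let $\xi_s$ be the configuration of the first $k$ particles. By the description of its jumps in the proof of Lemma \ref{transfer}, the drift of $S_k$ is $\sE(\xi_s)+O(1(Z_k\le R))$. The martingale part of $S_k$ has bounded jumps and bracket at most $Cku$. By Lemma \ref{slow}, we may apply Lemma \ref{transfer} to a constant multiple of $\sE+c_*Q_0$, with $\kappa=0$. Together with \eqref{eq:mart}, this gives w.o.p.
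\begin{equation}\label{eq:drag0}
S_k(s')-S_k(s)+c_*\sum_{j<k}G_j(I)\le\omega\big(G_k(I)+k+\sqrt{ku}\big).
\end{equation}
A union bound gives this for all $k\le t$ and all integer $s,s'$. Rounding the endpoints changes each term by $\preceq k$. So, after increasing $\omega$, it holds for all $I\subset[0,u]$.

Put $H_k=1+\sum_{j<k}G_j(I)$. If $\omega G_k(I)>c_*H_k/2$ for every $k\in[4n,8n]$, then
\[
H_{8n}\ge\Big(1+\frac{c_*}{2\omega}\Big)^{4n}\ge e^{r/C}.
\]
This is impossible for large $t$, since $H_{8n}\le1+t^2$. So $\omega G_k(I)\le c_*H_k/2$ for some $k\in[4n,8n]$. For this $k$, \eqref{eq:drag0} implies \eqref{eq:drag}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{spread}]
\emph{Step 1: reduction to a full block.} If $\eta'\le\eta$ and $\eta$ has $i$ more particles than $\eta'$, then
\[
X_{i+j}(\eta)\le X_j(\eta')\le X_j(\eta).
\]
Remove the first $k-1$ particles from the initial configuration. Then add particles so as to fill a long interval ending at $X_k(0)$, and translate this endpoint to $0$. By attractiveness and Lemma \ref{lower}, it suffices to prove
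\begin{equation}\label{eq:goal}
\sup_{s\le u}Y_1(s)\preceq\sqrt u\qquad\text{and}\qquad Y_{8n}(u)\le-\delta\sqrt{nu}\quad\text{w.o.p.}
\end{equation}
for a system with $N\ge t$ and $-j\le Y_j(0)\le0$ for all $j$.

\medskip
\emph{Step 2: the first particle.} Use Lemma \ref{drag} with $\lceil\omega r\rceil$ in place of $n$, and $I=[0,s]$. For every $s\le u$ it gives a $k\le8\lceil\omega r\rceil$ with $S_k(s)\preceq\sqrt u$. By Lemma \ref{lower}, $-Y_j(s)\preceq\sqrt u$ for $2\le j\le k$. Hence $Y_1(s)\preceq\sqrt u$, simultaneously for all $s\le u$. This is the first claim in \eqref{eq:goal}.

\medskip
\emph{Step 3: if the particles do not lag, they stay close and rarely touch.} Let $(\log t)^{C_0}\le n\le\sqrt u$ and $d=\delta\sqrt{nu}$, where $\delta$ will be chosen below. Take $C_0$ large. Then, for any fixed $\delta$ and large $t$, the right side of \eqref{eq:drag} is at most $nd$, and w.o.p.\ $\sup_{s\le u}Y_1(s)\le d$.

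Suppose that $Y_{8n}(u)>-d$. Then $S_k(u)\ge-8nd$ for all $k\le8n$. Since $S_k(0)\le0$, Lemma \ref{drag} with $I=[0,u]$ gives
\begin{equation}\label{eq:few}
\sum_{j<4n}G_j([0,u])\le18\,nd/c_* .
\end{equation}
With $I=[s,u]$, it gives a $k\in[4n,8n]$ such that
\[
-9nd\le S_k(s)\le2nd+(k-2n)Y_{2n}(s).
\]
So $Y_{2n}(s)\ge-6d$, and $X_1(s)-X_{2n}(s)\le7d$, for all $s\le u$. Put $\ell=7d/n=7\delta\sqrt{u/n}$, which tends to infinity with $t$. At every time $s\le u$, at least $n$ of the gaps $Z_1,\dots,Z_{2n-1}$ are at most $\ell$.

\medskip
\emph{Step 4: particles that stay close must touch.} Let
\[
\Psi=\sum_{j<2n}\psi(Z_j),\qquad\psi(z)=\ell^{-1}(2\ell-z)_+^2 .
\]
On $[0,\infty)$, the function $\psi$ is convex and $4$-Lipschitz, with values in $[0,4\ell]$. If $Z_{j-1},Z_j,Z_{j+1}>R$, the drift of $\psi(Z_j)$ is given by \eqref{eq:gap}. It is then nonnegative, and it equals $2/\ell$ when $Z_j\le\ell$. In all other cases the drift is bounded by a constant. The martingale part of $\Psi$ has bounded jumps and bracket at most $Cnu$. Hence, w.o.p.,
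\[
8n\ell\ge\Psi(u)-\Psi(0)\ge\frac2\ell\int_0^u\sum_{j<2n}1(Z_j\le\ell)\,ds-C\sum_{j\le2n}G_j([0,u])-(\log t)^C\sqrt{nu},
\]
with constants independent of $\delta$ and $C_0$. If $Y_{8n}(u)>-d$, insert \eqref{eq:few} and the conclusion of Step 3, and divide by $n\sqrt{nu}$. This yields
\[
\frac1{7\delta}\le C\delta+\frac{28\,\delta+(\log t)^C}{n}.
\]
For $\delta$ small and $C_0$ large, this is false for all large $t$. So $Y_{8n}(u)\le-d$ w.o.p., which is the second claim in \eqref{eq:goal}.
\end{proof}

\end{document}
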